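# BCS Theory Is Exact for the Unitary Fermi Gas with Many Spin States

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fermions with an even number $q$ of spin states and two-body point interactions in the singlet channel. For every scattering length, including the unitary limit, and every temperature and chemical potential, we prove that the pressure per spin state in the thermodynamic limit converges to that of BCS theory as $q\to\infty$. In particular, the Bertsch parameter tends to $0.5906\ldots$, and pairing sets in at the BCS critical temperature.

## 1. Introduction

A Fermi gas with point interactions of infinite scattering length has no small parameter. Its ground state energy is a universal multiple $\xi$ of that of the free gas, and the determination of $\xi$ is known as Bertsch's problem. The standard description of this gas, and of the crossover from Cooper pairs to molecules on either side of it, is the BCS theory of Leggett and others [13, 21]. That theory is an uncontrolled approximation. We refer to [25] for an overview.

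Little is known rigorously about the many-body problem. Frank and Seiringer [7] proved a Lieb–Thirring inequality, for any number $q$ of spin states, in a model whose point interactions involve arbitrarily many particles. That model turned out to have the thermodynamics of the free gas [17]. For the model with two-body interactions only [4, 6], stability was shown for $N+1$ and for $2+2$ particles [18]. The mathematical work on BCS theory, such as [8, 10], takes the BCS functional as its starting point. Derivations of it from a many-body Hamiltonian concern interactions of infinite or diverging range [1, 3]. We know of no rigorous computation of the equation of state of a Fermi gas at unitarity.

We shall compute it, at all temperatures and scattering lengths, in the limit of many spin states. The model is that of Nikolić and Sachdev [19] and of Veillette, Sheehy and Radzihovsky [24], who predicted the result by a formal saddle point expansion. It has only two-body point interactions, and for $q=2$ it is the usual spin $\frac12$ gas. The limit $q\to\infty$ is taken last, after the range has been sent to zero and the volume to infinity.

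The difficulty lies in this order of limits. Infinitely many pairing modes can fluctuate, and the kinetic and interaction energies both diverge. We control the fluctuations with a weak pairing field, as in the method of Bogolyubov Jr. [1]. That method handles a single mode. To handle all modes at once we use a theorem of Lee–Yang type [12, 15] and the correlation inequalities that follow from it, in the spirit of [2]. Related uses of positivity and of zero-free regions for fermions appear in [14, 22, 23]. Large momenta are treated by a bound on the pair density in terms of the square root of the one-particle density matrix.

## 2. Model and Main Result

Let $q=2n$, and label the spin states by $(\nu,\sigma)$ with flavor $\nu\in\{1,\dots,n\}$ and $\sigma=\pm$. The particles move on a torus of side $L\ge1$, and $\hbar=2m=1$. With $c_{\nu\sigma}(f)=\int f(x)c_{\nu\sigma}(x)\,dx$, the operator
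$$P(f)=\sum_{\nu=1}^n c_{\nu-}(f)\,c_{\nu+}(f)$$
annihilates a singlet pair. We write $P(x)=P(\delta_x)$.

We first regularize the model on a lattice of spacing $\epsilon$, with $L/\epsilon\in\mathbb N$. There $\int dx$ means $\epsilon^3\sum_x$, and $\int dk$ means $L^{-3}\sum_k$ over the momenta in the zone $\mathcal B=(-\pi/\epsilon,\pi/\epsilon]^3$. We write $f(x)=\int\hat f(k)e^{ikx}dk$. The dispersion is $\omega(k)=2\epsilon^{-2}\sum_i(1-\cos\epsilon k_i)$, so that $4k^2/\pi^2\le\omega\le k^2$.

Let $h=\omega-\mu$. To have access to the momentum distribution, we allow the chemical potential $\mu$ to be a bounded, continuous, even function of $k$. We also allow a pairing field $J(k)\geq0$ that is continuous, even and compactly supported. The case of main interest is constant $\mu$ and $J=0$. With $B_{\nu k}=c_{\nu-}(-k)c_{\nu+}(k)$ in terms of normalized plane waves, put
$$H_0=d\Gamma(h)-\sum_{\nu,k}J(k)\big(B_{\nu k}+B_{\nu k}^*\big),\qquad H^\epsilon=H_0-\frac gn\int P(x)^*P(x)\,dx .\tag{1}$$
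The coupling is tuned to give scattering length $a$, where $a^{-1}\in\mathbb R$:
$$\frac1g=\int_{\mathcal B}\frac{d^3k}{(2\pi)^3}\frac1{2\omega(k)}-\frac1{8\pi a}.$$
It is positive for small $\epsilon$.

For a function $\zeta(x)$ with values in Fock space, let
$$Q_\epsilon(\Psi,\zeta)=\langle\Psi,H_0\Psi\rangle-2\operatorname{Re}\int\langle\zeta(x),P(x)\Psi\rangle\,dx+\frac ng\int\|\zeta(x)\|^2dx .$$
Then $\langle\Psi,H^\epsilon\Psi\rangle=\min_\zeta Q_\epsilon(\Psi,\zeta)$. Let $D=d\Gamma(\omega+1)$ and $G_\epsilon\zeta=D^{-1}\int P(x)^*\zeta(x)\,dx$, and define $G_0$ in the same way in the continuum.

The domain $\mathcal D$ of the model with point interactions consists of the vectors $\Psi=\phi+G_0\zeta$ with boundedly many particles, where $\phi\in H^1$ and $\zeta$ has finitely many Fourier modes. The decomposition is unique, and the energy is
$$Q(\Psi)=\lim_{\epsilon\to0}Q_\epsilon(\phi_\epsilon+G_\epsilon\zeta,\zeta).\tag{2}$$
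Here $\phi_\epsilon$ is the part of $\phi$ with all momenta in $\mathcal B$. We check in Section 5 that the limit exists. For $q=2$ this is the quadratic form of [4, 6, 18], put on a torus and restricted to smooth charges $\zeta$.

At temperature $T=1/\beta$ the pressure per flavor is
$$p_L=\frac1{n\beta L^3}\log\,\sup\sum_ie^{-\beta Q(\Psi_i)},$$
with the supremum over finite orthonormal families in $\mathcal D$. At $T=0$ it is $-(nL^3)^{-1}\inf\{Q(\Psi):\|\Psi\|=1\}$.

To state the prediction of BCS theory, let
$$E=\sqrt{h^2+(\Delta+J)^2},\qquad F(k,\Delta)=2T\log\Big(2\cosh\frac{E}{2T}\Big)-h ,$$
with $F=E-h$ at $T=0$. Taking $h=k^2-\mu$, we define
$$\Omega(\Delta)=\frac{\Delta^2}{8\pi a}+\int_{\mathbb R^3}\Big(F(k,\Delta)-\frac{\Delta^2}{2k^2}\Big)\frac{d^3k}{(2\pi)^3},\qquad p^{\rm BCS}=\max_{\Delta\ge0}\Omega(\Delta).$$

**THEOREM 1.** *For all $a^{-1}\in\mathbb R$, $T\ge0$, $\mu$, $J$ and all even $q\geq 2$,*
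$$p^{\rm BCS}\le\liminf_{L\to\infty}p_L\le\limsup_{L\to\infty}p_L\le p^{\rm BCS}+Cq^{-1/82}.\tag{3}$$
*The constant $C$ depends only on upper bounds for $|a|^{-1}$, $T$, $|\mu|$, $J$ and the radius of the support of $J$.*

For $J=0$ and constant $\mu$, the function $\Omega$ is strictly concave in $\Delta^2$, so it has a unique maximizer $\Delta$. This is the BCS gap. At unitarity and $\mu>0$ it is positive exactly for $T<T_c\approx0.665\,\mu$ [21]. Physical quantities are (one-sided) derivatives of $p_L$, and we obtain the following.

**COROLLARY.** *Let $\mu$ be constant, let $\Delta$ and $E$ be those of the maximizer at $J=0$, and let first $L\to\infty$ and then $q\to\infty$.*

1. *For $T=0$, $a=\infty$, $\mu>0$ and $J=0$, define the Bertsch parameter by $p_L=\frac2{15\pi^2}\xi^{-3/2}\mu^{5/2}$. Then $\xi$ tends to its BCS value $0.5906\ldots$.*
2. *For $J=0$ the momentum distribution converges weakly to $\frac12\big(1-\frac hE\tanh\frac E{2T}\big)$, and the contact $8\pi\,\partial p_L/\partial a^{-1}$ converges to $\Delta^2$.*
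3. *Let $J=jJ_0$, where $j\to0$ and $jq^{1/82}\to\infty$. Then the pair amplitude $\frac12\partial p_L/\partial j$ converges to*
$$\int_{\mathbb R^3}J_0(k)\,\frac{\Delta}{2E}\tanh\frac E{2T}\,\frac{d^3k}{(2\pi)^3}.$$

**Remark 1.** At unitarity, part 1 gives the ground state energy per particle at density $\varrho$, namely $\xi\cdot\frac35(6\pi^2\varrho/q)^{2/3}$. This identifies, for large $q$, the constant that belongs in front of $q^{-2/3}$ in the energy bound of [7] when the interactions are purely two-body. The proof also gives the same error bound for the lattice model (1), uniformly in $\epsilon$ and $L$; see (13).

**Remark 2.** Theorem 1 does not determine $\xi$ for $q=2$, where the measured value is about $0.38$ [11]. Nor have we been able to let $j\to0$ at fixed $q$ in part 3, so superfluidity at finite $q$ is not proved here. The error in (3) is expected to be of order $1/q$ [19, 24].

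The proof has two ingredients. In Section 3 we show that a pairing field bounds the fluctuations of pairs at every center-of-mass momentum (Proposition 1). In Section 4 we bound the pair density by the one-particle density matrix (Proposition 2) and derive a priori estimates. The two are combined in Section 5. In Sections 3 and 4 we work on the lattice with $T>0$, so all operators are matrices.

## 3. Correlation Inequality

Let $f_1,\dots,f_m$ be real functions on the lattice, let $P_i=P(f_i)$, and put
$$H(z,z')=d\Gamma(h)-\frac gn\int P(x)^*P(x)\,dx-\sum_i\big(z_iP_i+z_i'P_i^*\big).$$
If $f$ is real and even and $f_x=f(\cdot-x)$, then $\int P(f_x)\,dx=\sum_{\nu,k}\hat f(k)^2B_{\nu k}$. Hence $H^\epsilon$ is of this form.

For a Gibbs state $\langle\cdot\rangle$ with Hamiltonian $H$, the Duhamel product is
$$(X,Y)=\frac1{\operatorname{tr}e^{-\beta H}}\int_0^1\operatorname{tr}\big(e^{-(1-s)\beta H}X^*e^{-s\beta H}Y\big)\,ds .$$

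**Proposition 1.** *Let $z_i=z_i'>0$ for all $i$, and let $A_i=P_i-\langle P_i\rangle$ in the Gibbs state of $H(z,z)$. Then $(A_l,A_i)\ge0$ for all $i,l$, and*
$$\beta\sum_lz_l\,(A_l,A_i)\le\langle P_i\rangle .\tag{4}$$

We deduce this from the following Lee–Yang property. Call a function *stable* if it has no zeros when all its variables have positive real part.

**Lemma 1.** *The function $Z(z,z')=\operatorname{tr}e^{-\beta H(z,z')}$ is stable. Moreover, $\operatorname{Re}\,\partial_{z_i}\log Z\ge0$ when all variables have positive real part.*

*Proof.* Consider first a single flavor and the polynomial
$$R(w)=\operatorname{tr}\prod_le^{-t_l\,d\Gamma(h)}(1+w_lO_l),\qquad t_l\ge0,$$
where each $O_l$ is $c_-(u_l)c_+(u_l)$ or its adjoint, with $u_l$ real. We claim that $R$ is stable.

The Fock space is the tensor product of two spinless ones. After conjugation of the first factor by $(-1)^{N(N-1)/2}$, where $N$ is its particle number, $c_-(u)c_+(u)$ becomes $c(u)\otimes c(u)$. Each coefficient of $R$ is therefore the square of a spinless trace.

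Let $I$ and $I'$ be the sets of annihilators and creators that occur in a given monomial. By Wick's theorem the spinless trace vanishes unless $|I|=|I'|$, and then it equals $\pm R(0)^{1/2}\det\Gamma_{II'}$. Here $\Gamma$ is the matrix of time-ordered contractions. It is real, since $h$ is a real matrix in position space.

Let $W$ and $W'$ be the diagonal matrices of the variables that belong to annihilators and to creators. The Cauchy–Binet formula gives
$$R(w)=R(0)\det\big(1+W\Gamma W'\Gamma^t\big)=R(0)\det W\,\det\big(W^{-1}+\Gamma W'\Gamma^t\big).$$
If all $\operatorname{Re}w_l>0$, the last matrix has positive definite Hermitian part, which proves the claim. For $n$ flavors, with each $O_l$ acting on one of them, the trace factorizes. So $R$ is again stable and has non-negative coefficients.

To include the interaction we use a result of Lieb and Sokal [15, Prop. 2.2]: if $R$ is a stable polynomial and $\kappa>0$, then $(1+\kappa\,\partial_w\partial_{w'})R$ is stable or identically zero. We apply it to two adjacent factors $(1+w'O'^*)(1+wO)$ and then let $w,w'\to0$. This replaces them by $1+\kappa O'^*O$. By Hurwitz's theorem the result is stable, since its constant term is positive.

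By Trotter's formula, $Z$ is a locally uniform limit of polynomials obtained in this way. It is positive for real $z=z'$, so it is stable, again by Hurwitz's theorem. For a stable polynomial, the logarithmic derivative in one variable is a sum of terms $(z_i-r)^{-1}$ with $\operatorname{Re}r\le0$. It thus has non-negative real part, and this passes to the limit. ∎

*Proof of Proposition 1.* Let $m_i=\partial_{z_i}\log Z$, which is real at positive arguments. Since $H(0,0)$ conserves the particle number, $Z(tz,z'/t)=Z(z,z')$. Hence
$$t\,m_i(tz,z'/t)=m_i(z,z').\tag{5}$$

Start from positive arguments and give one $z_l$ a small positive imaginary part. For $t=e^{-i\theta}$ with $0<\theta<\pi/2$, all components of $(tz,z'/t)$ have positive real part. Lemma 1 and (5) give $\operatorname{Re}(e^{i\theta}m_i)\ge0$. Letting $\theta\to\pi/2$ we find $\operatorname{Im}m_i\le0$. Therefore $\partial_{z_l}m_i\le0$ at positive arguments. The same argument with $z_l'$ and $t=e^{i\theta}$ shows that $\partial_{z_l'}m_i\ge0$.

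Differentiating (5) at $t=1$ now gives
$$\sum_lz_l'\,\partial_{z'_l}m_i=m_i+\sum_lz_l\,\partial_{z_l}m_i\le m_i .$$
At $z=z'$ we have $m_i=\beta\langle P_i\rangle$ and $\partial_{z_l'}m_i=\beta^2(A_l,A_i)$, so this is (4). ∎

## 4. Pair Bound

In this section $\langle\cdot\rangle$ is the Gibbs state of (1) with $J$ replaced by an even function $\tilde J\geq0$, and $\tilde p$ is its pressure per flavor. We write $\|X\|_\beta=\langle X^*X\rangle^{1/2}$ and
$$\gamma(k)=\langle c_{\nu\sigma}(k)^*c_{\nu\sigma}(k)\rangle,\qquad\alpha(k)=\langle B_{\nu k}\rangle,\qquad\Delta=\frac gn\|P(x)\|_\beta .$$
By symmetry these do not depend on $\nu$, $\sigma$ or $x$, and $\gamma$ is even. Also $0<\gamma\le1$ and $|\alpha|\le\sqrt\gamma$.

**Proposition 2.** *For every $f$,*
$$\|P(f)\|_\beta\le n\int|\hat f(k)|^2\sqrt{\gamma(k)}\,dk .\tag{6}$$

*Proof.* It suffices to treat one flavor. The probability density $w(t)=(2\cosh(\pi t/2))^{-1}$, familiar from the three-lines theorem, satisfies $\int w(t)e^{ist}dt=1/\cosh s$. Define $\hat u_t=\gamma^{-(1+it)/4}\hat f$ and $\hat v_t=\gamma^{(1+it)/4}\hat f$. Then
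$$c_-(f)c_+(f)=\frac12\int_{\mathbb R}w(t)\big[c_-(v_t)c_+(u_t)+c_-(u_t)c_+(v_t)\big]\,dt .$$
Indeed, the term with momenta $k$ and $k'$ is multiplied on the right side by $\cosh s\int w(t)e^{ist}dt=1$, where $s=\frac14\log(\gamma(k)/\gamma(k'))$.

In each product we move the factor with $v_t$ to the left and bound it by its operator norm $\|v_t\|_2$. The claim follows, because
$$\|v_t\|_2^2=\|c_\sigma(u_t)\|_\beta^2=\int|\hat f|^2\sqrt\gamma\,dk .\qquad∎$$

From now on $C$ denotes constants with the dependence stated in Theorem 1. We need two elementary facts.

The first concerns the number
$$\kappa_{\epsilon,L}=\frac1g-\int\frac{dk}{2(\omega+1)} .\tag{7}$$
It is bounded uniformly in $\epsilon\leq1$ and $L\geq 1$. It has a limit as $\epsilon\to0$, and this limit tends to $(1-a^{-1})/8\pi$ as $L\to\infty$. To see this, compare the sum with the integral over $\mathcal B$, cell by cell. The second derivatives of $(\omega+1)^{-1}$ are $O((1+k^2)^{-2})$ on $\mathcal B$. So the midpoint rule has total error $O(L^{-2})$, and dominated convergence applies to the errors as $\epsilon\to0$. The same theorem shows that the integral of $\frac1{2\omega}-\frac1{2(\omega+1)}$ over $\mathcal B$, with measure $d^3k/(2\pi)^3$, tends to $1/8\pi$.

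The second concerns the entropy $nL^3s$ of the state. By the definition of $\Delta$,
$$\tilde p=\frac{\Delta^2}g-2\int h\gamma\,dk+2\int\tilde J\operatorname{Re}\alpha\,dk+Ts .\tag{8}$$
Let $\lambda=\omega^{1/4}$. For any set $\mathcal L$ of momenta,
$$Ts\le\int_{\mathcal L}\big[2h\gamma-2(\Delta+J)|\alpha|+F(k,\Delta)\big]dk+\int_{\mathcal L^c}\big[2\lambda\gamma+2Te^{-\beta\lambda}\big]dk .\tag{9}$$
This is the Gibbs variational principle for a quadratic Hamiltonian. For $k\in\mathcal L$, we give the two modes in $B_{\nu k}$ the energy $h$ and a pairing field of modulus $\Delta+J$, aligned with $\alpha(k)$. For $k\notin\mathcal L$, we give them the energy $\lambda$ and no pairing field.

**Lemma 2.** *Assume that $\int\tilde J\,dk\le C$. For $\epsilon$ small enough, all $L\geq1$, all $n$ and all $R\ge1$,*
$$\tilde p+\Delta+\int\gamma\,dk\le C,\qquad\int_{\omega>R^2}\gamma\,dk\le\frac CR .$$

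*Proof.* Choose a constant $b\geq0$ such that $\tau=h-\lambda+b\geq\frac12(\omega+1)$, and let
$$X=2\int\tau\Big(\sqrt\gamma-\frac\Delta{2\tau}\Big)^2dk .$$
By (6) with $f=\delta$, we have $\Delta^2/g\le-\Delta^2/g+2\Delta\int\sqrt\gamma\,dk$. We insert this into (8) and use (9) with $\mathcal L=\emptyset$. The result is
$$\tilde p\le-\Delta^2\Big(\frac1g-\int\frac{dk}{2\tau}\Big)-X+2b\int\gamma\,dk+C .$$
The bracket is bounded, by (7) and because $\tau^{-1}-(\omega+1)^{-1}=O((\omega+1)^{-7/4})$. Hence
$$\tilde p+X\le C\Big(1+\Delta^2+\int\gamma\,dk\Big).\tag{10}$$

The definition of $X$ implies that
$$\int_{\omega>R^2}\gamma\,dk\le C\Big(\frac X{R^2}+\frac{\Delta^2}R\Big),\tag{11}$$
while the momenta with $\omega\le R^2$ contribute at most $CR^3$ to $\int\gamma\,dk$. On the other hand, $\gamma\le1$ gives
$$X\ge\int_{\omega\le R^2}\Big(\frac{\Delta^2}{4\tau}-2\tau\Big)dk\ge\frac{R\Delta^2}C-CR^5$$
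when $R$ is large and $\epsilon\le1/R$.

If $R$ is a large enough constant, the right side of (10) is thus at most $X/2+C$. The vacuum as a trial state shows that $\tilde p\ge0$. So $\tilde p$, $X$ and $\Delta$ are bounded, and (11) gives the remaining claims. ∎

## 5. Proof of Theorem 1

We treat $T>0$. The constants are uniform as $T\to0$, and the same arguments then give the case $T=0$. Let $p_{\epsilon,L}$ be the pressure per flavor of $H^\epsilon$, and let
$$\Omega_{\epsilon,L}(\Delta)=-\frac{\Delta^2}g+\int F(k,\Delta)\,dk=-\kappa_{\epsilon,L}\Delta^2+\int\Big(F(k,\Delta)-\frac{\Delta^2}{2(\omega+1)}\Big)dk .\tag{12}$$
The last integrand is $O((1+k^2)^{-2})$. Hence $\Omega_{\epsilon,L}\to\Omega$, locally uniformly in $\Delta$, as $\epsilon\to0$ and then $L\to\infty$.

### The upper bound on the lattice

We shall show that, for small $\epsilon$ and all $L\geq1$,
$$p_{\epsilon,L}\le\max_{0\le\Delta\le C}\Omega_{\epsilon,L}(\Delta)+Cn^{-1/82}.\tag{13}$$
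By Lemma 2 we may assume that $n$ is large. Put
$$K=n^{1/41},\qquad M=K^4,\qquad\eta=M^{-4}.$$

Fix a smooth function $0\le\theta\le1$ with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$. Define $\chi_K$ by $\hat\chi_K=\theta(\omega/K^2)$, and $\chi_M$ likewise. Then $\|\chi_K\|_2^2\le CK^3$ and $\|\chi_K\|_1\le C$. For the second bound, note that $\chi_K=\delta$ if $K>4/\epsilon$. Otherwise $|\partial^\ell\hat\chi_K|\le C_\ell K^{-|\ell|}$, so $\chi_K$ is the periodization of a function bounded by $CK^3(1+K|x|)^{-4}$.

Let $f_1=\chi_M$ and $f_2=\chi_M-\chi_K$. We work in the Gibbs state with pairing field
$$\tilde J=J+\eta\big(\hat f_1^{\,2}+\hat f_2^{\,2}\big).$$
The extra field changes the pressure by at most $C\eta M^3=C/M$, and Lemma 2 applies.

*Step 1: Fluctuations.* Let $f$ be $f_1$ or $f_2$, and let $A_x=P(f_x)-\langle P(f_x)\rangle$. Each translate $f_x$ enters the Hamiltonian with $z=\eta\epsilon^3$. Proposition 1 says that $(A_x,A_0)\ge0$ and
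$$\beta\eta\int(A_x,A_0)\,dx\le n\|f\|_2^2\le CnM^3 .$$
The Fourier transform of $x\mapsto(A_x,A_0)$ is supported in a set of measure at most $CM^3$, and it is bounded by its value at zero. With $A=A_0$ we conclude that
$$\beta(A,A)\le CnM^6/\eta=CnM^{10}.\tag{14}$$

To pass to an ordinary expectation value we use the inequality of Falk and Bruch [5] in the form
$$\tfrac12\langle A^*A+AA^*\rangle\le(A,A)+\tfrac12\sqrt{\beta(A,A)\,\big\langle[A^*,[H,A]]\big\rangle}\,,\tag{15}$$
where $H$ is the Hamiltonian of the state. It follows from the spectral representation and $x\coth x\le1+|x|$.

The quadratic part of $H$ contributes one term per flavor to the double commutator. Their sum is at most $CnM^2\|f\|_2^4\le CnM^8$.

For the interaction, let $P(f,f')$ be the symmetric bilinear form with $P(f,f)=P(f)$. For real $f$ and $f'$,
$$\|P(f,f')\|_\beta\le n\|f\|_2\Big(\int|\hat f'|^2\gamma\,dk\Big)^{1/2}.\tag{16}$$
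Let $Y_y=[P(f)^*,P(y)]$. The anticommutation relations give
$$Y_y^*=f(y)\sum_{\nu,\sigma}c_{\nu\sigma}(y)^*c_{\nu\sigma}(f)-nf(y)^2,\qquad[P(f)^*,Y_y^*]=-2f(y)\|f\|_2^2\,P(f,\delta_y)^* .$$
The interaction therefore contributes
$$\frac gn\int\Big(2f(y)\|f\|_2^2\,\big\langle P(f,\delta_y)^*P(y)\big\rangle-\langle Y_y^*Y_y\rangle\Big)dy\le2n\Delta\,\|f\|_1\|f\|_2^3\Big(\int\gamma\,dk\Big)^{1/2}.$$
By Lemma 2 this is at most $CnM^{9/2}$. Together with (14) and (15), we obtain
$$\|A\|_\beta\le Cn^{1/2}M^5=CnK^{-1/2}.\tag{17}$$

*Step 2: The pair density.* By bilinearity,
$$P(\delta)=P(\delta-\chi_K)+\big[P(f_1)-P(f_2)\big]+2P(\chi_K,\delta-\chi_M).$$
We bound the first term by Proposition 2. By (17), the second term may be replaced by its expectation value, which is $n\int(1-(1-\hat\chi_K)^2)\alpha\,dk$. By (16) and Lemma 2, the third term has norm at most $CnK^{3/2}M^{-1/2}=CnK^{-1/2}$.

Let $\mathcal L=\{\omega\le K^2\}$. Since $\hat\chi_K=1$ on $\mathcal L$ and $|\alpha|\le\sqrt\gamma$ everywhere, we arrive at
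$$\frac\Delta g\le\int_{\mathcal L}|\alpha|\,dk+\int_{\mathcal L^c}\sqrt\gamma\,dk+CK^{-1/2}.\tag{18}$$

*Step 3: Comparison with BCS theory.* In (8) we write $\Delta^2/g=-\Delta^2/g+2\Delta\cdot\Delta/g$ and use (18), (9) and $\Delta\le C$. For large $K$ the field $J$ vanishes on $\mathcal L^c$. The terms with $\gamma$ and $|\alpha|$ on $\mathcal L$ cancel, and we are left with
$$\tilde p\le-\frac{\Delta^2}g+\int_{\mathcal L}F(k,\Delta)\,dk+\int_{\mathcal L^c}\big[2\Delta\sqrt\gamma-2(h-\lambda)\gamma\big]dk+CK^{-1/2}.$$
On $\mathcal L^c$ we have $h-\lambda\ge\omega/2$ and $F\ge E-h\ge\Delta^2/(2h)-\Delta^4/(8h^3)$. Therefore
$$2\Delta\sqrt\gamma-2(h-\lambda)\gamma\le\frac{\Delta^2}{2(h-\lambda)}\le F(k,\Delta)+C\omega^{-7/4}.$$
The integral of $\omega^{-7/4}$ over $\mathcal L^c$ is at most $CK^{-1/2}$. Hence $\tilde p\le\Omega_{\epsilon,L}(\Delta)+CK^{-1/2}$, which proves (13).

### The limit of zero range

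We now fix $n$ and $L$. For $\Psi=\phi+G_\epsilon\zeta$ on the lattice, completing the square gives
$$Q_\epsilon(\Psi,\zeta)=\langle\phi,D\phi\rangle+\langle\Psi,(H_0-D)\Psi\rangle+\frac ng\int\|\zeta(x)\|^2dx-\langle G_\epsilon\zeta,DG_\epsilon\zeta\rangle .\tag{19}$$
The operator $H_0-D$ is bounded on vectors with boundedly many particles.

If $\zeta$ has finitely many modes, normal ordering turns the last term into a finite sum plus the fully contracted term. Take a component of $\zeta$ with pair momentum $p$ on which $D=d$. On it, the fully contracted term and the term with $1/g$ combine to $n$ times
$$\kappa_{\epsilon,L}+\int\Big(\frac1{4(\omega(k)+1)}+\frac1{4(\omega(p-k)+1)}-\frac1{\omega(k)+\omega(p-k)+2+d}\Big)dk .$$
For fixed $p$ and $d$ the integrand is $O((1+k^2)^{-2})$, uniformly in $\epsilon$. So the limit (2) exists. By (19), it is also the limit along any sequence whose regular parts $\phi$ converge in $H^1$ and whose charges $\zeta$ converge in a fixed finite-dimensional space.

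Take a finite orthonormal family in $\mathcal D$. Its lattice approximations converge in norm, and $\langle\Psi,H^\epsilon\Psi\rangle\le Q_\epsilon(\Psi,\zeta)$ on their span. Peierls' inequality then gives $p_L\le\liminf_{\epsilon\to0}p_{\epsilon,L}$. With (12) and (13), this proves the upper bound in (3).

### The lower bound

On the lattice, the choice $\zeta=\Delta\Psi$ shows that
$$H^\epsilon\le H_\Delta:=H_0-\Delta(B+B^*)+nL^3\Delta^2/g,\qquad B=\sum_{\nu,k}B_{\nu k}.$$
The pressure of $H_\Delta$ is $\Omega_{\epsilon,L}(\Delta)$. Its eigenvectors contain arbitrarily many singular pairs in the limit, however, so we must approximate them by elements of $\mathcal D$. We may assume $\Delta>0$. In this part the constants may depend on $n$, $L$, $\Delta$ and the eigenvector, but not on $\epsilon$ or on the radius $R$ below.

Consider an eigenvector $\Psi$ with given quasi-particle occupation numbers and eigenvalue $\mathcal E$. Let $R_0$ be so large that $J$ vanishes and no quasi-particles are present for $|k|>R_0$. For $R\ge R_0$ we can write
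$$\Psi=e^{S_R}\Phi_R,\qquad S_R=\sum_\nu\sum_{|k|>R}s_kB_{\nu k}^*,\qquad s_k=\frac\Delta{h+E}=\frac\Delta{2(\omega+1)}+O(k^{-4}),$$
where $\Phi_R$ involves only momenta $|k|\le R$. Define the pairs
$$X=(\Psi,\Delta\Psi),\qquad X_R=\big((1+S_R)\Phi_R,\ \Delta\Phi_R\big).$$
Then $Q_\epsilon(X)=\mathcal E\|\Psi\|^2$. Since $\sum_{|k|>R}s_k^2=O(1/R)$, the two components of $X-X_R$ have norms $O(R^{-1})$ and $O(R^{-1/2})$.

On pairs whose second component does not depend on $x$, the Hermitian form of $Q_\epsilon$ is
$$Q_\epsilon\big((\Psi',\zeta');(\Psi,\zeta)\big)=\langle\Psi',r_1\rangle+\langle\zeta',r_2\rangle,$$
$$r_1=H_0\Psi-B^*\zeta,\qquad r_2=\frac{nL^3}g\zeta-B\Psi .$$
We claim that $r_1,r_2=O(1)$ for $X$, and that $r_1=O(R)$ and $r_2=O(R^{1/2})$ for $X_R$.

To see this, let $B_<$ and $H_<$ be the parts of $B$ and $H_0$ with $|k|\le R$, and let $\sigma_R=n\sum_{R_0<|k|\le R}s_k=O(R)$. Since $\sum s_k^2$ is bounded,
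$$B_<\Phi_R=\sigma_R\Phi_R+O(1).$$
The eigenvalue equation and $E-h=\Delta s_k$ then give
$$(H_<-\Delta B_<^*)\Phi_R=O(1).$$
By (7), $L^3\Delta/g-\sum_{|k|>R_0}s_k=O(1)$. If $R$ is so large that all of $\mathcal B$ is included, these three relations are the claim for $X$.

For $X_R$ we use in addition that $2hs_k-\Delta=O(k^{-4})$. The only new terms that are not $O(1)$ are then $S_RH_<\Phi_R$ in $r_1$ and $S_RB_<\Phi_R$ in $r_2$. We have $\|B_<^*\Phi_R\|^2\le\|B_<\Phi_R\|^2+O(R^3)$, so $H_<\Phi_R=O(R^{3/2})$. The two terms are thus $O(R)$ and $O(R^{1/2})$, as claimed.

It follows that, for $R'\ge R$,
$$|Q_\epsilon(X-X_R;X)|\le CR^{-1/2},\qquad|Q_\epsilon(X-X_{R'};X-X_R)|\le C(R/R')^{1/2}.$$
Let $\bar X$ be the average of $X_R$ over $R=2^iR_0$, $m<i\le2m$. Then
$$Q_\epsilon(\bar X)=\mathcal E\|\Psi\|^2+O(1/m),$$
and the first component of $\bar X$ differs from $\Psi$ by $O(2^{-m})$.

Now let $\epsilon\to0$ at fixed $m$. The vector $\bar X$ has boundedly many particles, and its charge converges in a fixed finite-dimensional space. Its regular part converges in $H^1$, because the coefficient of $B_{\nu k}^*$ in it is $O(k^{-4})$. We obtain an element of $\mathcal D$ whose energy, after normalization, is $\lim_{\epsilon\to0}\mathcal E+O(1/m)$.

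For finitely many eigenvectors we can use the same $R_0$. The resulting vectors are then orthogonal, since they are orthogonal in the modes $|k|\le R_0$ and agree in all other modes. Letting $m\to\infty$ and then exhausting the eigenvectors, we find
$$p_L\ge\lim_{\epsilon\to0}\Omega_{\epsilon,L}(\Delta).$$
Letting $L\to\infty$ and maximizing over $\Delta$ gives the lower bound in (3). ∎

*Proof of the Corollary.* Part 1 is (3), together with the known numerical value of the BCS pressure [13, 24].

The function $p_L$ is convex in $(\mu,a^{-1},J)$. At $J=0$ and constant $\mu$ the maximizer of $\Omega$ is unique. So the derivatives of $p^{\rm BCS}$ there, one-sided in $J$, are the partial derivatives of $\Omega$ at that maximizer. Convergence of convex functions implies convergence of their derivatives wherever the limit is differentiable, which gives part 2.

For part 3, convexity gives
$$\frac{p_L(j)-p_L(0)}j\le\frac{\partial p_L}{\partial j}\le\frac{p_L(2j)-p_L(j)}j .$$
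By (3), after $L\to\infty$ we may replace $p_L$ by $p^{\rm BCS}$ on both sides, with an error $Cq^{-1/82}/j$. Both sides then tend to the right derivative of $p^{\rm BCS}$ at $j=0$, which is twice the stated integral. ∎
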